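\documentclass[oneside]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\qq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
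\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Det}{Det}

\begin{document}

\title{Hilbert modular forms and Hirose's refinement of Gross's leading term conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirose constructed an enhanced Stickelberger element from Shintani zeta values and conjectured that it gives an exact formula for localized Rubin--Stark elements. When the split places are finite, we prove this conjecture for every abelian extension of every totally real field, in every rank and without inverting any prime. When some split places are real, we prove that Hirose's element is the localization of a global element of Rubin's lattice, and that his conjecture follows from the $2$-part of the equivariant Tamagawa number conjecture. The proof realizes Hirose's element as the constant term of a Hilbert modular form modulo $\ell^m$ and computes this constant term by a determinant of traces.
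\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the exact formula for localized Rubin--Stark elements conjectured in \cite{Hi1}. We prove it unconditionally at finite places. At real places the existence of Rubin--Stark elements is itself open. There we prove an unconditional form of the formula, which becomes the conjectured one under the equivariant Tamagawa number conjecture.

\subsection{Hirose's conjecture}

Let $F$ be a totally real field of degree $n$. Let $S\supset S_\infty$ and $T$ be disjoint finite sets of places, and let $V=\{v_1,\dots,v_r\}\subsetneq S$. Condition (C1) of \cite{Hi1} consists of the following.
\begin{itemize}
\item $V\not\supset S_\infty$.
\item The residue characteristics of the primes in $T$ are distinct, and none of them occurs in $S$.
\item $T$ contains two primes of degree one, or one prime $\eta$ of degree one with $N\eta\ge n+2$.
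\end{itemize}

Let $H/F$ be a finite abelian extension, unramified outside $S$, in which $V$ splits completely. Fix a place $w_j$ of $H$ above each $v_j$. As in \cite[\S3]{Hi1}, we regard Rubin's lattice $\Lambda_{H,S,T}$ as a submodule of $(\cO_{H,S,T}^\times)^{\otimes r}\otimes\Z[\Gal(H/F)]$. There is a unique $\epsilon_{H,S,T}\in\R\otimes\Lambda_{H,S,T}$ whose image under
\[
u_1\otimes\dots\otimes u_r\otimes[g]\longmapsto\prod_j(-\log|u_j|_{w_j})[g]
\]
is $\lim_{s\to0}s^{-r}\Theta_{H,S,T}(s)$. The Rubin--Stark conjecture says that it lies in $\Lambda_{H,S,T}$.

Choose open subgroups $J_v\subset F_v^\times$ for $v\in S$ and put $N_v=F_v^\times/J_v$. The places $w_j$ give a map
\[
\loc_J:\Lambda_{H,S,T}\to N_{v_1}\otimes\dots\otimes N_{v_r}\otimes\Z[\Gal(H/F)].
\]
Under (C1), Hirose uses Shintani zeta values to construct an enhanced Stickelberger element $\hat\Theta_{S,T,V,J}$. The construction involves a place $v_0\in S_\infty\setminus V$ and a sign $e$. The existence of this element implies that $\Theta_{K,S,T}$ lies in the product of the augmentation ideals of the decomposition groups at $V$. Its leading term $\epsilon^{\rm an}_J$, the \emph{analytic Rubin--Stark element}, lies in the target of $\loc_J$.

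\begin{conjecture}[{\cite[Conjectures 4.2 and 4.7]{Hi1}}]\label{conj}
Assume (C1) and the Rubin--Stark conjecture. Then $\loc_J(\epsilon_{H,S,T})=\epsilon^{\rm an}_J$ for all $J$.
\end{conjecture}

This refines Gross's leading term conjecture.

\subsection{The main theorem}

\begin{thm}\label{main}
Assume (C1).
\begin{enumerate}
\item If $V$ contains no real place, then Conjecture \ref{conj} is true.
\item If $V$ contains a real place, then there is $\epsilon'\in\Lambda_{H,S,T}$ such that $\loc_J(\epsilon')=\epsilon_J^{\rm an}$ for all $J$.
\item Suppose that $V$ contains a real place, and that the $2$-part of the equivariant Tamagawa number conjecture at $s=0$ holds for the abelian extensions of $F$. Then $\epsilon_{H,S,T}\in\Z_2\otimes\Lambda_{H,S,T}$ and $\loc_J(\epsilon_{H,S,T})=\epsilon_J^{\rm an}$ for all $J$.
\end{enumerate}
In all cases $\epsilon_J^{\rm an}$ is independent of $(v_0,e)$.
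\end{thm}

In (2) and (3) the target of $\loc_J$ is killed by $2$, so only the prime $2$ matters. All three parts come from one unconditional identity, Theorem \ref{general}. We do not prove the Rubin--Stark conjecture at real places, and the hypothesis of (3) is stronger than the $2$-part of that conjecture for the single extension $H/F$.

\subsection{Earlier work and the method}

For $r=1$ and $V$ finite, the formula goes back to Dasgupta \cite{Da} and Dasgupta--Spie\ss\ \cite{DS}; their versions are compared in \cite{DHS}. Dasgupta and Kakde \cite{DK2} proved it up to a root of unity when the residue characteristic $p$ of $v_1$ is odd and $H\cap F(\mu_{p^\infty})$ is totally real. The root of unity in rank one is the subject of \cite{Ho}. Hirose \cite{Hi2} proved the order of vanishing in general. He also proved a version of his formula when $\#S=r+1$ and all of $S$ splits in $H$. Dasgupta, Kakde and Silliman \cite{DKS} proved the minus part of the equivariant Tamagawa number conjecture. It gives the Rubin--Stark conjecture and Gross's leading term conjecture for finite $V$, and it is our main input.

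The passage from Gross's conjecture to the exact formula in \cite{Da} uses auxiliary ramified primes. It loses information when their Euler factors vanish, which always happens modulo $2$ at the trivial character. We construct instead a Hilbert modular form whose constant term is congruent to a given coordinate of $\epsilon^{\rm an}_J$, and whose other coefficients are explicit (Section \ref{sec:form}). Galois representations then express the constant term through the other coefficients (Section \ref{sec:det}).

This is a form of Ribet's method, in the tradition of \cite{DDP,DK2,DKSW}. It is closest in spirit to the work of Darmon, Pozzi and Vonk \cite{DPV} on real quadratic fields. The cocycles $\kappa_v$ below are those of \cite{DS}, and ramified smoothing primes are used in \cite{DK1}. The use of equivariant coherent cohomology follows Kings and Sprang \cite{KS}. Cocycles made of products of Kronecker series appear in \cite{BCG}. Lemma \ref{trace} was suggested by Ng's cord algebra \cite{Ng}.

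\section*{Notation}

We write $O$ and $O_v$ for the integers of $F$ and $F_v$, $\A_f$ for the finite adeles, $\mathfrak d$ for the different, and $\sgn$ for the sign of the norm. We put $F_\R=F\otimes\R$ and $V_f=V\setminus S_\infty$. Reciprocity maps send a uniformizer $\varpi_v$ to the arithmetic Frobenius $\sigma_v$, and we omit them from the notation. Complex conjugation at a real place $v$ is $c_v$. The involution $g\mapsto g^{-1}$ of a group ring is written $\#$.

We fix a prime $\ell$, an isomorphism $\C\simeq\overline\Q_\ell$, and continuous homomorphisms $\phi_v:F_v^\times\to\Z/\ell^m$ for $v\in V$. If $V$ contains a real place, we take $\ell^m=2$ and let $\phi_v$ be the sign at each real $v\in V$. We put
\[
\phi(u_1\otimes\dots\otimes u_r\otimes[g])=\prod_j\phi_{v_j}(u_j)[g].
\]
Decomposing each $N_v$ into cyclic groups shows that such maps separate the elements of the target of $\loc_J$. Let $\cO$ be the ring of integers of a sufficiently large finite unramified extension of $\Q_\ell$, and put $\Bbbk=\cO/\ell^m$. A \emph{test function} is a locally constant function of compact support. We write $\mathcal S(X)$ for the test functions on $X$.

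\section{Zeta elements and admissible multipliers}\label{sec:zeta}

\subsection{Definition of $P$ and $z$}

In this section $K/F$ is a finite abelian extension with group $\mathfrak G$. Let $\Sigma$ and $T\neq\emptyset$ be disjoint finite sets of primes, and put $\bar\Sigma=\Sigma\cup S_\infty$. We assume that no prime of $T$ divides $\ell$, and that $K/F$ is unramified outside $\bar\Sigma\cup T$ and tame at $T$. The smoothing factor of $L(\chi,s)$ at $\eta\in T$ is $1-\chi(\eta)N\eta^{1-s}$, where $\chi(\eta)=0$ if $\chi$ ramifies at $\eta$. Stickelberger and Rubin--Stark elements are defined with this convention.

For a profinite group $\cG$ mapping to $\mathfrak G$, let $I(\cG)\subset\Z_\ell[[\cG]]$ be the augmentation ideal and put
\[
M(\cG)=\Z_\ell[\mathfrak G]\,\widehat\otimes_{\Z_\ell[[\cG]]}\,I(\cG),\qquad dg=1\otimes(g-1).
\]
Linear maps out of $M(\cG)$ are the same as continuous cocycles on $\cG$. Let $\cG_v\subset\Gal(\overline F/F)$ be a decomposition group and $M_v=M(\cG_v)$. Let $\iota_v:M_v\to\Z_\ell[\mathfrak G]$ be given by $dg\mapsto g-1$. Let $\cG_{\Sigma,T}$ be the Galois group of the maximal extension of $F$ unramified outside $\bar\Sigma\cup T$. We assume that $\Sigma$ is \emph{large}, meaning that $\bigoplus_{v\in\Sigma}M_v\to M(\cG_{\Sigma,T})$ is onto.

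Let $P=P_\Sigma^T=\Z_\ell\otimes V^T_{\bar\Sigma}(K)$, where $V^T_{\bar\Sigma}(K)$ is the Ritter--Weiss module of \cite[\S2.1]{DKS}. That module is the kernel of a local-to-global map formed from the analogues of $M$ for the relative Weil groups. Both sides of that map are cohomologically trivial, so $P$ is free of rank $\#\bar\Sigma-1$ over $\Z_\ell[\mathfrak G]$. Completion at $\ell$ and class field theory give an exact sequence
\begin{equation}\label{presentation}
P\to\bigoplus_{v\in\bar\Sigma}M_v\to M(\cG_{\Sigma,T})\to0.
\end{equation}
The common kernel of the $\iota_v$ on $P$ is $\Z_\ell\otimes\cO^\times_{K,\bar\Sigma,T}$. The module $P$ of a subfield is obtained by taking coinvariants.

Order $\bar\Sigma$, and let $u$ be its $i$-th place. For linear forms $d_v$ ($v\ne u$) on $P$, put $\Det_u(d_v)=(-1)^i\bigwedge_{v\neq u}d_v$. This is a linear form on $\det P$.

For a character $\chi$ of $\mathfrak G$, let $l_v^\chi$ be the form on $\C\otimes P$ given by the following cocycle of the local Weil group. It is $\chi(g)-1$ if $\chi(\cG_v)\ne1$, and $-\log|g|_v$ otherwise. These forms satisfy exactly one linear relation: the sum of those with $\chi(\cG_v)\neq1$ vanishes, or the sum of all of them if $\chi=1$. The \emph{zeta element} $z\in\C\otimes\det P$ is defined by
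\[
\Det_u(l_v^\chi)(z)=L^*_{\bar\Sigma,T}(\chi^{-1},0)\quad\text{for all }\chi,
\]
where $u$ is any place occurring in the relation. In particular
\begin{equation}\label{stick}
\Det_u(\iota_v)(z)=\Theta_{K,\bar\Sigma,T}.
\end{equation}
The $\ell$-part of the equivariant Tamagawa number conjecture says that $z$ is a basis of $\det P$; see \cite{BKS} and \cite[\S1.1]{DKS}. We use two known cases, for $T$ unramified.

\begin{thm}\label{known}
\begin{enumerate}
\item \textup{(\cite[Theorem 1]{DKS})} If $K$ is a CM field with complex conjugation $c$, then the odd part of $z$ is a basis of $\det P/(1+c)$.
\item \textup{(\cite{BG,Fl})} If $F=\Q$, then $z$ is a basis of $\det P$.
\end{enumerate}
\end{thm}

\begin{lem}\label{indep}
The set of $\lambda\in\C[\mathfrak G]$ with $\lambda z\in\det P$ is independent of $(\Sigma,T)$.
\end{lem}

\begin{proof}
For adding an unramified prime $\fq$ to $\Sigma$ or to $T$, this is the usual computation. The two modules differ by $\Z_\ell[\mathfrak G]$ in the first case and by $\Z_\ell[\mathfrak G]/(\sigma_\fq-N\fq)$ in the second.

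It remains to move a tame prime $\eta$ from $\Sigma$ to $T$. There is an exact sequence
\[
0\to P_\Sigma^{T\cup\eta}\to P_{\Sigma\cup\eta}^T\to M_\eta\to0.
\]
Let $\sigma$ be a Frobenius and $\gamma$ a generator of tame inertia. The module $M_\eta$ is generated by $d\sigma$ and $d\gamma$ with the single relation
\[
(\sigma-\nu)\,d\gamma=(\gamma^{N\eta}-1)\,d\sigma,\qquad\nu=1+\gamma+\dots+\gamma^{N\eta-1}.
\]
So $\det M_\eta$ has a basis given, at each character, by whichever of $d\sigma/(\sigma-\nu)$ and $d\gamma/(\gamma^{N\eta}-1)$ is defined. The form $l^\chi_\eta$ sends it to $1$ if $\chi$ is ramified. Otherwise it sends it to the leading coefficient of $(1-\chi^{-1}(\eta)N\eta^{-s})/(1-\chi^{-1}(\eta)N\eta^{1-s})$. In both cases this is the ratio of the two leading terms.
\end{proof}

\subsection{Definition of admissible multipliers}

\begin{defn}
An \emph{admissible multiplier} is a family $\lambda=(\lambda_K)$ of elements of $\C[\Gal(K/F)]$, compatible under projection, such that $\lambda_Kz\in\det P$ for all $K$ and $\chi(\lambda_K)=1$ for all totally odd $\chi$. If $F=\Q$ we require $\lambda=1$.
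\end{defn}

Totally odd characters factor through the maximal CM subfield of $K$. Hence, by Theorem \ref{known} and Lemma \ref{indep}, the possible $\lambda_K$ for a given $K$ form a nonempty compact set. So admissible multipliers exist. Under the $\ell$-part of the equivariant Tamagawa number conjecture, $\lambda=1$ is admissible.

We fix an admissible $\lambda$ from now on. The right side of \eqref{stick} is supported on totally odd characters, so \eqref{stick} also holds for $\lambda z$.

Let $V\subsetneq S\subset\bar\Sigma$, and let $H\subset K$ be unramified outside $S\cup T$ and split at $V$. For $v\in\bar\Sigma\setminus S$, let $o_v:M_v\to\Z_\ell[\Gal(H/F)]$ be the unramified cocycle with value $\sigma_v$ at Frobenius. Thus $\iota_v=(1-\sigma_v^{-1})o_v$. Put
\begin{equation}\label{columns}
d_v=\phi_v\quad(v\in V),\qquad d_v=\iota_v\quad(v\in S\setminus V),\qquad d_v=o_v\quad(v\notin S).
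\end{equation}

\begin{lem}\label{RS}
We have $\lambda\epsilon_{H,S,T}\in\Z_\ell\otimes\Lambda_{H,S,T}$. For every $u\in S\setminus V$,
\[
\phi(\lambda\epsilon_{H,S,T})=\Det_u(d_v)(\lambda z).
\]
\end{lem}

\begin{proof}
This is the argument of \cite[\S5]{BKS}. We may assume $K=H$. Contract $z$ with the forms $d_v$ for $v\notin V\cup\{u\}$, using the sign prescribed by $\Det_u$. At a character with more than $r$ zeros the result vanishes, because one of these forms is zero or they are linearly dependent. At the other characters it lies in the $r$-th exterior power of the $S$-units, and the definition of $z$ shows that its regulator is $L^*_{S,T}(\chi^{-1},0)$. So the contraction is $\epsilon_{H,S,T}$.

Hence $\lambda\epsilon_{H,S,T}\in\bigwedge^rP$. The $(S,T)$-units are saturated in $P$, which gives the first claim. For $v\in V$, the form $d_v$ restricts on units to $x\mapsto\sum_g\phi_v(g^{-1}x)[g]$. The second claim now follows from the description of $\Lambda_{H,S,T}$ in \cite[Proposition 3.3]{Hi1}.
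\end{proof}

\section{A formula for the analytic Rubin--Stark element}\label{sec:shintani}

\subsection{Abel sums and cones}

Let $f$ be a function from a $\Q$-vector space to a commutative ring. Suppose that $Df$ has finite support for some linear combination $D$ of translations whose augmentation $D_0$ is a unit. We then define the \emph{Abel sum} $\sum f=D_0^{-1}\sum Df$. It is independent of $D$, linear in $f$, and invariant under linear changes of variable. All infinite sums over cones below are Abel sums. By Shintani's method, the smoothed zeta values at $0$ used in \cite{Hi1} are the Abel sums of the corresponding functions (see \cite[\S6.1]{Da}).

Let $w\in F_\R$ have coordinate $e$ at $v_0$ and $0$ elsewhere. Let $\sigma=(x_1,\dots,x_n)$ be a basis of $F_\R$. For $a,b\in F_\R$, write $a=\sum a_ix_i$ and $b_i=\Tr(x_ib)$. Write $a_i\succ0$ if the $i$-th coordinate of $a+\varepsilon w$ is positive for small $\varepsilon>0$. Put
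\[
\Xi_\sigma(a,b)=\sgn\det(\sigma)\prod_{i=1}^n(\one_{a_i\succ0}-\one_{b_i<0}),\qquad\Xi_\sigma(a)=\Xi_\sigma(a,0).
\]
Then $\Xi_\sigma(a)$ is the Shintani cocycle of \cite[\S2.3]{Hi1}.

A finite subset of $F_\R^\times$ is \emph{generic} if any $n$ vectors taken from it and from the coordinate axes are linearly independent. The generic subsets of a Zariski dense set form an acyclic simplicial complex, so they may be used to compute group homology. For generic $\sigma$ we have $\Xi_\sigma(a,b)=\Xi_{\sigma'}(a)$, where $\sigma'$ is obtained by \emph{flipping} each vertex $x$ with $\Tr(xb)<0$ to $-x$.

We will use the following fact several times.
\begin{itemize}
\item[(D)] Let $\sum n_\sigma\sigma$ be a finite reduced cycle whose simplices are bases of a real vector space. The signed number of its cones containing a general vector is the degree of a map to a sphere. So this number is zero if all vertices lie in a closed half-space.
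\end{itemize}
In particular $\sigma\mapsto\Xi_\sigma(a,b)$ is a cocycle on generic simplices whenever $b\neq0$.

\subsection{Definition of $Z_{S,T}$}

From now on a \emph{level} $J$ is a family of open subgroups $J_v\subset O_v^\times$ for the finite $v\notin V$. We require $J_v=O_v^\times$ outside $S\cup T$, and $J_v\in\{O_v^\times,1+v\}$ for $v\in T$. For real $v\notin V$ put $J_v=\R_{>0}$. Put
\[
G=\A_F^\times\Big/F^\times\prod_{v\in V}F_v^\times\prod_{v\notin V}J_v,\qquad
\Gamma=\{x\in F^\times\mid x\in J_v\text{ for all }v\notin V\}.
\]
Let $H_J$ be the class field of $G$. The group $\Gamma$ is free abelian of rank $n-1+\#V_f$, and $\sgn$ is trivial on it as a $\Bbbk$-valued character.

\begin{lem}[Perucca \cite{Pe}]\label{primes}
For infinitely many primes $\fq$ of degree one, the image of $\Gamma$ in $(O/\fq)^\times$ has order prime to $\ell$.
\end{lem}

This is the main theorem of \cite{Pe}, applied to the point of a split torus given by a basis of $\Gamma$. That point generates a Zariski dense subgroup.

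Ideles act on functions by $(t\Phi)(a)=\Phi(a/t)$. For $v\in V_f$ define cocycles of $F_v^\times$ by
\[
\kappa_v^0(t)=(1-t)\one_{O_v}\in\mathcal S(F_v^\times),\qquad
\kappa_v(t)=(1-t)(\phi_v\one_{O_v})\in\mathcal S(F_v).
\]
The second function is constant near $0$ and is extended by continuity.

Up to sign, $(\bigcup_v\kappa_v^0)\cap[\Gamma]$ is the sum of the fundamental classes of the unit group $\Gamma\cap O^\times$, one for each $\Gamma$-orbit of valuations at $V_f$. We orient the fundamental class $[\Gamma]$ so that these are the classes of signed fundamental domains \cite[Theorem 2.6]{Hi1}. The orientation is immaterial if $V$ contains a real place. Put
\[
\kappa=\Big(\bigcup_{v\in V_f}\kappa_v\Big)\cap[\Gamma]\in H_{n-1}\Big(\Gamma,\mathcal S\big(\textstyle\prod_{v\in V_f}F_v\big)\Big).
\]

Let $F_0\subset F^\times$ be the group of elements that are positive at $v_0$ and prime to the residue characteristics of $T$. Represent $\kappa$ by a cycle $\sum\sigma\otimes\Phi_\sigma$ with vertices in $F_0$. For a $J$-invariant test function $\Phi$ on the finite adeles outside $V$, put
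\[
Z(\Phi)=\sum_\sigma\sum_{a\in F^\times}\Xi_\sigma(a)\Phi_\sigma(a)\Phi(a).
\]
We apply this to translates of the function $\Phi_{S,T}$ with components
\[
\begin{cases}
\one_{J_v}&v\in S,\\
\one_{O_v}-Nv\cdot\one_{vO_v}&v\in T,\ J_v=O_v^\times,\\
\one_{J_v}-\one_{vO_v}&v\in T,\ J_v=1+v,\\
\one_{O_v}&\text{otherwise}.
\end{cases}
\]
We always keep the first two conditions of (C1). Suppose that $T$ contains a prime $\eta\nmid\ell$ of degree one. The component at $\eta$ is then a combination of nontrivial characters of $O/\eta$, so the Abel sums exist in $\Bbbk$. They also make sense under (C1) when $J_v=O_v^\times$ for all $v\in T$, because integral test functions then have integral Abel sums \cite[Proposition 2.5]{Hi1}.

By the cocycle relation, $Z(\Phi)$ does not depend on the cycle. The group $F_v^\times$ fixes the class of $\kappa_v$, so $Z(x\Phi)=\sgn(x)Z(\Phi)$ for $x\in F_0$. Hence we may define
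\[
Z_{S,T}=\sum_{s\in G}Z(s\Phi_{S,T})[s]\in\Bbbk[G],
\]
where $s$ is represented by a finite idele that is a unit at the residue characteristics of $T$. The same relation gives
\begin{equation}\label{odd}
(1+c_v)Z_{S,T}=0\qquad(v\in S_\infty,\ v\neq v_0).
\end{equation}
The transfer of a fundamental class is a fundamental class. Therefore $Z_{S,T}$ is compatible with change of level.

\subsection{Proof that $Z_{S,T}$ computes Hirose's element}

We use the notation of \cite[\S\S1--2]{Hi1}. The formulas there for $\mathcal L$ and $\vartheta$ contain $[y^{-1}]$ and $\iota(\mathfrak a)$. With the arithmetic reciprocity map, these must be read as $[y]$ and $\iota(\mathfrak a)^{-1}$ in order that $\hat\Theta$ lift the Stickelberger element. We read them so.

\begin{prop}\label{hirose}
Assume (C1), $J_v=O_v^\times$ for $v\in T$, and $H=H_J$. Take $J_v\subset\ker\phi_v$ for $v\in V$. Then $\phi(\epsilon^{\rm an}_J)=Z_{S,T}$.
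\end{prop}

\begin{proof}
The modules $B(W)$ are acyclic, so $\vartheta$ lifts uniquely to the hyperhomology $\mathbb H_0(F^\times,B(\bullet))$. A compatible system represents this lift, and $\hat\Theta$ is its image under $\mathcal L$ in $\mathbb H_0(F^\times,R(\bullet))$. By Shapiro's lemma we may work with $F_0$ and with cones positive at $v_0$.

Let $\mathscr K$ be the module of $(n-1)$-chains with vertices in $F_0$, modulo boundaries and twisted by $\sgn$. We enlarge Hirose's module of cones to $\mathscr K\otimes\Z[\text{signs}]$, so that the sign label of a cone is unrelated to its vertices. The map $\mathcal L$ extends, with the label as archimedean component. The terms remain acyclic. Indeed $\mathscr K$ is an $(n-1)$-st syzygy, and the remaining factor is induced from $F_0\cap O^\times\simeq\Z^{n-1}$. By \cite[Proposition 1.10]{Hi1}, $\hat\Theta$ is unchanged.

The enlarged complex is a tensor product of $\mathscr K$, a factor for the places outside $V$, and a two-term complex for each $v\in V$. For real $v$ this is the augmentation $\Z[\{\pm1\}]\to\Z$, whose kernel is generated by $1-c_v$. For finite $v$ it is the inclusion $\mathcal S(F_v^\times)^{O_v^\times}\to\mathcal S(F_v)^{O_v^\times}$, whose cokernel is $\Z$, generated by $\one_{O_v}$.

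Let $\Gamma_0$ and $G_0$ be the groups $\Gamma$ and $G$ for the level with all $J_v=O_v^\times$. By this description, $[\Gamma_0]$ defines a hyperhomology class for each element of $G_0$. Its component in $H_0(F^\times,B(V))$ is obtained by capping with $\bigcup\kappa_v^0$ and multiplying by $1-c_v$ for each real $v\in V$. Summing over $G_0$ gives one signed fundamental domain for each narrow ideal class, which is $\vartheta$. So this sum is the lift of $\vartheta$.

We now apply $\mathcal L$ and $\phi$, one place at a time. At a real $v\in V$, the element $1-c_v$ maps to $1\in\F_2$. At $v\in V_f$, the local class is represented by $\one_{O_v}$ together with $\kappa^0_v$. We map it to $\mathcal S(F_v)\otimes[\Z[N_v]\to\Z]$ and subtract the coboundary of $\one_{O_v}\otimes[1]$. We obtain the cocycle whose value at $t$ is
\[
a\longmapsto\one_{O_v}(a)([a]-[1])-\one_{tO_v}(a)([a]-[t]),
\]
and $\phi_v$ sends this to $\kappa_v(t)$. At a finite $v\in S\setminus V$, the function $\one_{O_v^\times}$ maps to $\sum_{y\in O_v^\times/J_v}\one_{yJ_v}[y]$. By Shapiro's lemma this replaces $(\Gamma_0,G_0)$ by $(\Gamma,G)$. The result is $Z_{S,T}$.
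\end{proof}

\section{The construction of a Hilbert modular form $f$}\label{sec:form}

Throughout this section and the next we assume the following.
\begin{itemize}
\item[(C2)] $T=\{\eta\}$, where $N\eta=p\ne\ell$ is a prime, $J_\eta=1+\eta$, and $S\setminus V$ contains a finite place $\fr$.
\end{itemize}
Fix a nontrivial character $\psi$ of $O/\eta=\F_p$. The Gauss sum $\fg=\sum_{t\in\F_p^\times}\psi(t)[t]^{-1}$ is a unit of $\cO[\F_p^\times]$. Fix $s\in G$, represented by a finite idele that is trivial at $S$ and above $p$.

\subsection{Definition of the test functions}

Let $t$ act on functions of two variables by $(t\Phi)(a,b)=\Phi(a/t,tb)$. For $v\in V_f$ put
\[
g_v(a,b)=\one_{O_v}(ab)\big(\one_{a\in O_v}\phi_v(a)+\one_{b\notin O_v}\phi_v(b)\big),\qquad\tilde\kappa_v(t)=(1-t)g_v.
\]
Then $\tilde\kappa_v(t)$ is $\one_{O_v}(ab)$ times the sum of $\kappa_v(t)(a)$ and a function of $b$. The latter is $0$ near $0$ and $-\phi_v(t)$ near $\infty$. So $\tilde\kappa_v(t)\in\mathcal S(F_v^2)$, and $\tilde\kappa_v$ restricts to $\kappa_v$ on $b=0$. On a hyperbola $ab=\nu\neq0$, the function $g_v$ equals $\phi_v(\nu)\one_{O_v}(\nu)$ for small $a$ and vanishes for large $a$. Hence
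\begin{equation}\label{hyperbola}
\tilde\kappa_v|_{ab=\nu}\ \text{ is cohomologous to }\ \phi_v(\nu)\one_{O_v}(\nu)\,\kappa_v^0.
\end{equation}

Represent $(\bigcup\tilde\kappa_v)\cap[\Gamma]$ by a cycle of generic simplices with vertices in $F_0$. Its $\Gamma$-translates span a locally finite simplicial complex $\cT$. They define a $\Gamma$-invariant locally finite cycle $\sum_{\sigma\in\cT}\sigma\otimes\Phi_\sigma$.

Choose a prime $\eta'$ as in Lemma \ref{primes}. We require its residue characteristic $p'$ to be odd and prime to $\ell p\mathfrak d$, to $S$, to $s$, and to the vectors $x_i^*$ of the trace-dual basis of every $\sigma\in\cT$. Let $\psi'$ be a nontrivial character of $O/\eta'$, and let $\varphi$ be its average over $\Gamma$. Let $G'$ be defined like $G$, with $J_{\eta'}=\Gamma\cdot(1+\eta')$. This does not change $\Gamma$. For finite $v\notin V$ put
\[
\Phi_v(a,b)=\begin{cases}
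\one_{J_v}(a)\one_{O_v}(b)&v\in S,\\
\one_{1+\eta}(a)\one_{1+\eta}(b)&v=\eta,\\
\one_{O_v}(a)\one_{O_v}(b)\varphi(b)&v=\eta',\\
\one_{O_v}(a/s_v)\one_{O_v}(s_vb)&\text{otherwise}.
\end{cases}
\]
For $y\in\A_f^\times$ define $\ba(y)=\prod_v\ba_v(y_v)\in\Bbbk[G']$ by
\[
\ba_v(y)=\phi_v(y)\one_{O_v}(y)\quad(v\in V_f),\qquad
\ba_v(y)=\sum_{t\in F_v^\times/J_v}\Phi_v(t,y/t)[t]\quad(v\notin V).
\]
Let $\pr(X)$ be the coefficient of $1$ in $X\prod_{v\in S_\infty\setminus V}(1-c_v)$. By the definition of $G'$,
\begin{equation}\label{coeff}
\pr\ba(y)=\prod_{v\in V_f}\ba_v(y_v)\sum_{a\in F^\times/\Gamma}\sgn(a)\prod_{v\notin V}\Phi_v(a,y_v/a).
\end{equation}

Identify a point $(j,j')\in\F_p^2$ with the function $\psi(ja)\one_{j'+\eta}(b)$ on $O_\eta^2$. Then $SL_2(\F_p)$ acts on functions on $(O/\eta)^2$. The function $\Phi_\eta=p^{-1}\sum_j\psi(-j)(j,1)$ is an eigenvector of the upper unipotent group. The Weyl element $\mathbf w:(j,j')\mapsto(j',-j)$ satisfies
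\[
\mathbf w\Phi_\eta=p^{-1}\psi(a)\psi(b)\quad\text{on }O_\eta^2.
\]
Neither function involves the point $(0,0)$.

By a Hilbert modular form we mean a holomorphic adelic form on $GL_2$ of parallel weight and any level. We write the expansion of its component at $y\in\A_f^\times$ as $a_0(y;f)+\sum_{\nu\gg0}a(\nu y;f)\qq^\nu$. The normalization is the arithmetic one: for a good prime $v$ and a unit $y_v$, we have $a(y;T_vf)=a(y\varpi_v;f)$. Full level $\eta$ and the action of $SL_2(\F_p)$ refer to the level structure of the next subsection.

\begin{prop}\label{form}
There is a Hilbert modular form $f$ of some weight $k\ge3$, of full level $\eta$ at $\eta$, with the following properties.
\begin{enumerate}
\item $a(y;f)=0$ unless $y_\eta\in1+\eta$.
\item $a(y;f)$ lies in $\cO$ and reduces to $\pr\ba(y)$.
\item $p\,a_0(1;\mathbf wf)$ lies in $\cO$ and reduces to the coefficient of $s$ in $\fg Z_{S,\eta}$.
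\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Definition of $h_y$}

Fix $y\in\A_f^\times$, trivial above $pp'$. Put
\[
\Psi_\sigma(a,b)=\Phi_\sigma(a,yb)\prod_{v\notin V}\Phi_v(a,y_vb).
\]
Take a finite set of simplices that contains the star of a representative of each $\Gamma$-orbit of faces of $\cT$. Choose fractional ideals $L,L'$ and an ideal $\fn=N\eta$, with $\ell^m\mid N$ and $N$ prime to $pp'$. We require that, for these simplices, $\Psi_\sigma$ without the factor $\varphi$ is a function on $L/\fn L\times\fn^{-1}L'/L'$. We may take $L$ and $\eta^{-1}L'$ prime to $pp'$.

Consider the Tate variety $\Hom(L,\mathbb G_m)/\qq^{L'}$, where the point $\qq^b$ sends $a$ to $\qq^{ab}$. Let $Y/\cO$ be the moduli scheme of Hilbert--Blumenthal abelian varieties $A$ with the same polarization module, a full level $p'$ structure, and an $O$-linear isomorphism
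\[
\Hom(L/\fn L,\mathbb G_m)\times\fn^{-1}L'/L'\simeq A[\fn]
\]
compatible with the Weil pairing. It is smooth over $\cO$. Over $\Bbbk$ it is an Igusa variety, and the level structure gives a generator $\omega_0$ of $\Omega^n_A$.

The level $p'$ structure gives a line bundle $\cM$ of order $p'$ on $A$, rigidified at $0$, whose multiplier on the Tate variety is $\psi'$. It is canonically trivial on the formal neighbourhood of the torsion of order prime to $p'$. Put $\Gamma'=\Gamma\cap(1+\eta')$. For $t\in\Gamma'\cap O$ we have $[t]^*\cM=\cM$ canonically.

Let $B$ be a noetherian $\Bbbk$-algebra and $A\in Y(B)$. Let $\mathcal Z$ be the union of the subschemes $(A[\eta]\setminus0)+A[N']$ for $N'$ prime to $pp'$, and let $U=A\setminus\mathcal Z$. Cohomology of such a complement means the direct limit.

The bundle $\cM$ is algebraically trivial but nontrivial on each fibre, so $R\Gamma(A,\cM)=0$. Hence $R\Gamma(U,\cM)$ is concentrated in degree $n-1$, where it equals $\mathcal N=H^n_{\mathcal Z}(A,\cM)$. The monoid $\Gamma'\cap O$ acts on the Godement complexes by pull-back. We invert this action, which is an exact operation, without changing notation. Restriction to the zero section is then a morphism $\mathcal N[1-n]\to B$ in the derived category of $\Gamma'$-modules. It gives a map
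\[
{\rm Eis}:H_{n-1}(\Gamma',\mathcal N)\to B,
\]
functorial in $B$.

A function $\Psi$ on $L/\fn L\times\fn^{-1}L'/L'$ is a linear form on the affine algebra of $A[\fn]$. By residue duality and $\omega_0$, it defines a local cohomology class $\delta(\Psi)$. For our functions this class is supported on $\mathcal Z$. Let $z$ be the torus coordinate at the component $b$. Then $\delta(\Psi)$ is represented there by the rational function
\begin{equation}\label{fraction}
\sum_a\Xi_\sigma(a)\Psi(a,b)z^{-a},
\end{equation}
for any basis $\sigma$ of $F$. Indeed, let $l_1,\dots,l_n$ be a positively oriented basis of a sublattice $L_1$. The total residue of $z^{a-a'}\omega_0/\prod(1-z^{-l_i})$ is $1$ if $a-a'\in L_1$ and $0$ otherwise.

It follows that $[t]^*\delta(\Psi)=\sgn(t)\delta(t\Psi)$. To check this, extend the level structure to all torsion prime to $pp'$ by a faithfully flat base change. Since $\ell$ is nilpotent, the formal group of $A$ is then that of the torus, and $[t]^*z^a=z^{ta}$.

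Thus $\sum_{\sigma\in\cT/\Gamma'}\sigma\otimes\delta(\Psi_\sigma)$ is a cycle, where the factor $\varphi$ is omitted. Applying $[\Gamma:\Gamma']^{-1}{\rm Eis}$ to it defines
\[
h_y\in H^0(Y_\Bbbk,\cO_Y).
\]
By construction, $\mathbf wh_y$ is obtained in the same way from $\mathbf w\Phi_\eta$.

\subsection{The $\qq$-expansion of $h_y$}

Let $\mu\in F$ be totally positive, with $\mu\mathfrak d\eta$ prime to $pp'$. Let $A_\mu$ be the specialization of the Tate variety under $\qq^\nu\mapsto\qq^{\Tr(\mu\nu)}$. Such $\mu$ are dense in the positive orthant, so these specializations determine a holomorphic $\qq$-expansion.

\begin{lem}\label{explicit}
After fixing a universal sign in the definition of ${\rm Eis}$,
\begin{equation}\label{expansion}
h_y(A_\mu)=\sum_{\sigma\in\cT/\Gamma}\ \sum_{a,b\in F}\Psi_\sigma(a,b)\,\Xi_\sigma(a,\mu b)\,\qq^{\Tr(\mu ab)},
\end{equation}
where each coefficient is an Abel sum. The same holds for $\mathbf wh_y$, with $\mathbf w\Phi_\eta$ in place of $\Phi_\eta$.
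\end{lem}

\begin{proof}
Put $A=A_\mu$. For a vertex $x$ of $\cT$, the primitive vector of $L$ on the ray through $x$ is a character. It maps $A$ onto a Tate curve $E_x$ with connected kernel. Since $x$ and $\mu\mathfrak d\eta$ are prime to $p$, this map is injective on $A[\eta]$. Let $D_x\subset A$ be the inverse image of the torsion points of order divisible by $p$. Then
\[
\mathcal Z\subset D_x,\qquad0\notin D_x,\qquad[t]^{-1}D_x=D_{tx}.
\]
For a simplex $\tau$ put $U_\tau=A\setminus\bigcup_{x\in\tau}D_x$.

If $\tau$ has $n$ vertices, then $U_\tau$ is affine. Otherwise $\tau$ is a face of some $\sigma$ and omits a vertex $x_i$. Then $U_\tau$ is stable under translation by the elliptic curve in $A$ with direction $x_i^*$. The periods of this curve are $L'\cap\Q\mu^{-1}x_i^*$, and $\psi'$ is nontrivial on them by the choice of $\eta'$. So $\cM$ is nontrivial on the curve, and $R\Gamma(U_\tau,\cM)=0$.

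Consider the composite of $R\Gamma(U,\cM)\to B$ with the map from $B$ to the cochain complex $C^\bullet(\cT,B)$. It factors through the total complex of the $R\Gamma(U_\tau,\cM)$. By the preceding paragraph, this total complex is quasi-isomorphic to its subcomplex $\prod_\sigma H^0(U_\sigma,\cM)$ in degree $n-1$. Therefore ${\rm Eis}$ is computed on cycles in $\cT$ by the cochain $\sigma\otimes\alpha\mapsto s_{\sigma,\alpha}(0)$. Here $s_{\sigma,\alpha}\in H^0(U_\sigma,\cM)$ is the unique section whose \v Cech class with support in $\bigcap_{x\in\sigma}D_x$ is $\alpha$.

For a single $\sigma$, the section $s_{\sigma,\delta(\Psi)}$ is also defined for $\cO$-valued $\Psi$, and it commutes with base change. So we may compute it over $\C$. We claim that it is
\[
\sum_b\psi'(b)\sum_a\Psi(a,b)\,\Xi_\sigma(a,\mu b)\,\qq^{\Tr(\mu ab)}z^{-a}.
\]
In the coordinates $(a_i,b_i)$, this is a finite sum of products of one-variable Kronecker series, with poles on the $D_{x_i}$. For each $b$ the inner sum is, as a rational function, \eqref{fraction} evaluated at $z/\qq^b$. This is because flipping a vertex changes a cone by a union of lines. So the series has multiplier $\psi'$ and the required polar part. Putting $z=1$ and averaging over $\Gamma/\Gamma'$ gives \eqref{expansion}.
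\end{proof}

\begin{lem}\label{orbit}
For $a,b\in F^\times$ the sum $\sum_{\sigma\in\cT}\Psi_\sigma(a,b)\Xi_\sigma(a,\mu b)$ is finite. It vanishes unless $ab\gg0$, and then it equals
\[
\sgn(a)\prod_{v\in V_f}\ba_v(aby_v)\prod_{v\notin V}\Phi_v(a,y_vb).
\]
\end{lem}

\begin{proof}
For generic $\sigma$, we claim that $\|a\|\,\|b\|\le C_\sigma\|ab\|$ on the support of $\Xi_\sigma$. On the support all $a_ib_i$ are nonnegative. By compactness it suffices to exclude a point with $a\ne0$, $b\neq0$, $ab=0$ and all $a_ib_i\ge0$.

At such a point $\sum a_ib_i=0$, so every $a_ib_i=0$. Let $W$ be the set of places with $a_v\neq0$, and let $I=\{i\mid a_i\neq0\}$. Genericity gives $\#W+\#I>n$. But $b$ is orthogonal to the axes in $W$ and to the $x_i$ with $i\in I$, and these vectors span $F_\R$. This contradiction proves the claim.

So for fixed $(a,b)$, the $\gamma\in\Gamma$ with $\Xi_{\gamma\sigma}(a,\mu b)\neq0$ are bounded in $F_\R^\times/\R_{>0}$. A test function bounds their valuations at $V_f$. Hence the sum is finite, and the same is true for any chain of generic simplices in $F_\R^\times$.

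By (D), the sum depends only on the homology class of the cycle restricted to the hyperbola through $(a,b)$. It is unchanged by transfer to the totally positive subgroup of $\Gamma$. After this transfer we may choose all vertices in the orthant of $b$, so that no vertex is flipped. The sum then vanishes unless $a$ lies in that orthant. In that case \eqref{hyperbola} and the orientation of $[\Gamma]$ give its value.
\end{proof}

\begin{lem}\label{qexp}
We have $h_y(A_\mu)=\sum_{\nu\gg0}\pr\ba(\nu y)\,\qq^{\Tr(\mu\nu)}$. The constant term of $p\,\mathbf wh_1(A_\mu)$ is the coefficient of $s$ in $\fg Z_{S,\eta}$.
\end{lem}

\begin{proof}
Terms of \eqref{expansion} with $a=0$ vanish because of the factor $\Phi_\fr$. Group the other terms according to the face $\tau=\{x_i\mid a_i\neq0\}$. We obtain a sum over $\tau\in\cT/\Gamma$ of the Abel sums of the functions
\[
f_\tau(a,b)=\sum_{\sigma\supset\tau}\Psi_\sigma(a,b)\Xi_\sigma(a,\mu b),
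\]
where $a$ has support exactly $\tau$. Write $b_i=\Tr(\mu x_ib)$. If $\tau$ is not a top simplex, then $f_\tau(a,b)$ is $\prod_{x_i\in\tau}(\one_{a_i>0}-\one_{b_i<0})$ times a degree in $F_\R/\langle\tau\rangle$. This is the degree of the link of $\tau$, taken with coefficients $\Psi_\sigma(a,b)$ and flipped according to $\mu b$.

Consider $h_y$. On the support of $\Psi_\sigma$ we have $b\in1+\eta$, so $b_i\notin\Z_p$, and in particular $b_i\ne0$. For a fixed exponent of $\qq$ there are therefore finitely many possibilities for $a$ and $(b_i)_{x_i\in\tau}$. Fix these, so that $b$ varies in an affine space.

The vertices of the link cut this space into finitely many cells. Each unbounded cell has a nonzero direction of recession, which is orthogonal to $\tau$. For $b$ in such a cell, the flipped link lies in the closed half-space defined by this direction. So $f_\tau$ vanishes there by (D). Thus each $f_\tau$ contributes a finite sum to each coefficient, and we may rearrange the terms by $\Gamma$-orbits of $(a,b)$. Lemma \ref{orbit} and \eqref{coeff} give the first claim.

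In the constant term of $\mathbf wh_1$ we have $b_i=0$ for all $x_i\in\tau$. If $b\neq0$, the flipped link lies in the closed half-space defined by $\mu b$, so $f_\tau(a,b)=0$. The terms with $b=0$ give $p^{-1}Z(s\Phi)$, where $\Phi$ is $\Phi_{S,\eta}$ with its $\eta$-component replaced by
\[
\psi\one_{O_\eta}=\sum_{t\in\F_p^\times}\psi(t)\,t(\one_{1+\eta}-\one_{\eta O_\eta}).
\]
This gives the second claim.
\end{proof}

\subsection{Proof of Proposition \ref{form}}

We first lift $h_y$ to a classical form. Let $X/\cO$ be the Deligne--Pappas moduli scheme with the prime-to-$\ell$ part of the level of $Y$. Dividing $A$ by the $\ell$-part of the subgroup $\fn^{-1}L'/L'$ gives an \'etale map $Y\to X$. On special fibres it is finite over the ordinary locus.

We use the following properties of the minimal compactification $X^*$ (\cite{Ch}, \cite[\S9]{Si}). It is normal and projective, and the Hodge bundle is ample on it. Its completed local rings at the cusps are given by the Tate varieties, and have the form $\cO[[\qq^\nu]]^E$ for a group of units $E$ permuting the monomials.

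Let $\mathsf H$ be a lift of a power of the Hasse invariant. After raising it to a power, $\mathsf H$ restricts on $Y_\Bbbk$ to a power of $\omega_0$. Let $Y^*$ be the normalization of $X^*$ in $Y$. Then $Y^*[1/\mathsf H]$ is affine. A cusp in the closure of $Y_\Bbbk$ is given by a Tate variety with a level structure classified by $Y$, and its completed local ring again has the form $\cO[[\qq^\nu]]^E$. So $Y_\Bbbk$ together with these cusps is open and closed in $Y^*[1/\mathsf H]_\Bbbk$.

The reduction of $\cO[[\qq^\nu]]^E$ is $\Bbbk[[\qq^\nu]]^E$, since $E$ permutes the monomials. For $n\geq2$ this ring contains the expansion of $h_y$, by the Koecher principle. For $n=1$ it does so because $h_y$ is the reduction of an Eisenstein series of weight one. Hence $h_y$ extends over these cusps and lifts to a function $f_y/\mathsf H^j$ on $Y^*[1/\mathsf H]$.

We have obtained a classical form $f_y$ of some weight $k\geq3$ with $f_y=h_y\omega_0^k$ on $Y_\Bbbk$. Since $p\ne\ell$, we may project $f_y$ to the eigenspace of the upper unipotent subgroup of $SL_2(\F_p)$ that contains $h_y$. Its expansion is then supported on $\nu\in1+\eta O_\eta$.

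It remains to assemble an adelic form. The function $\ba$ is invariant under a compact open subgroup $\mathcal U\subset\A_f^\times$ with $\eta$-component $1+\eta$. Choose representatives $y_1=1,y_2,\dots$ of $\A_f^\times/F_+^\times\mathcal U$, trivial above $pp'$. Choose lifts $f_{y_i}$ of a common weight, and let $\fn'$ be a sufficiently deep level with $\eta$-part $\eta$.

By Chevalley's theorem on congruence subgroups of units, there is an open $\mathcal U'\subset\mathcal U$, with the same $\eta$-component, whose totally positive global units are squares of totally positive units congruent to $1$ modulo $\fn'$. Consider the level consisting of the matrices congruent to $1$ modulo $\fn'$ with determinant in $\mathcal U'$. A form of this level is an arbitrary collection of classical forms on congruence subgroups of $SL_2(F)$, indexed by representatives $y_iu$ ($u\in\mathcal U$) of $\A_f^\times/F_+^\times\mathcal U'$. Let $f$ have component $f_{y_i}$ at $y_iu$. Lemma \ref{qexp} gives the required properties. \qed

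\section{The constant term as a determinant}\label{sec:det}

\subsection{A determinant of traces}

Let $\cA$ be a commutative ring. Call vectors in $\cA^2$ \emph{proportional} if any two of them have determinant zero. For $u=0,\dots,d$, let $\mathcal R_u\subset\cA^2$ be a module of proportional row vectors. For $j=1,\dots,d$, let $\gamma_j\in\cA$ and let $B_{ju}$ be a $2\times2$ matrix with rows in $\mathcal R_u$. Assume that
\[
\gamma_j+\sum_{u=0}^dB_{ju}=0.
\]
Put
\[
\Delta=\sum_{W\subset\{1,\dots,d\}}\ \prod_{j\notin W}\gamma_j\sum_{\pi\in\mathfrak S_W}\sgn(\pi)\prod_{(j_1\cdots j_i)}\tr(B_{j_1j_2}B_{j_2j_3}\cdots B_{j_ij_1}),
\]
where the last product runs over the cycles of $\pi$.

\begin{lem}\label{trace}
\begin{enumerate}
\item $\Delta\cdot\det(x,x')=0$ for all $x\in\mathcal R_u$, $x'\in\mathcal R_{u'}$ and all $u,u'$.
\item Suppose that every $B_{ju}={\rm diag}(B'_{ju},B''_{ju})$ is diagonal and that $B''_{j0}=0$ for all $j$. Then $\Delta=\det(B'_{ju})_{1\le j,u\le d}$.
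\end{enumerate}
\end{lem}

\begin{proof}
(1) For each $u$, adjoin to $\cA$ a row vector $e_u$. For each of the finitely many relevant rows $x\in\mathcal R_u$, adjoin a scalar $b_x$ with the relation $x=b_xe_u$. The $2\times2$ minors generate the ideal of the Segre embedding. So $\cA$ is the degree zero part of the resulting graded ring, and we may work in that ring.

Now $B_{ju}=b_{ju}e_u$ with column vectors $b_{ju}$. Put $C_{ju}=e_jb_{ju}+\gamma_j\delta_{ju}$. Expanding by cycles shows that $\Delta=\det(C_{ju})_{1\le j,u\le d}$. Moreover
\[
\sum_{u=0}^dC_{ju}e_u=e_j\Big(\gamma_j+\sum_uB_{ju}\Big)=0.
\]
Write $e_u=(\alpha_u,\beta_u)$. Let $\Delta_u$ be the signed maximal minors of the $d\times(d+1)$ matrix $C$, with $\Delta_0=\Delta$. Cramer's rule gives $\Delta_u\alpha_{u'}=\Delta_{u'}\alpha_u$, and likewise for $\beta$. Therefore
\[
\Delta_0(\alpha_u\beta_{u'}-\alpha_{u'}\beta_u)=\alpha_0(\Delta_u\beta_{u'}-\Delta_{u'}\beta_u)=0.
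\]

(2) Each trace is a sum of two products. So, in terms of principal minors,
\[
\Delta=\sum_W\det(B')_W\cdot\det(B''+{\rm diag}(\gamma_j))_{W^c}.
\]
The entries of row $j$ of the second matrix have sum $-\sum_{u\in W}B''_{ju}$. Proportionality gives $B'_{iu}B''_{ju}=0$, so $\det(B')_W$ kills these row sums. Hence all terms with $W^c\neq\emptyset$ vanish.
\end{proof}

\subsection{Definition of $\Delta$}

Write the form of Proposition \ref{form} as $f=\sum_\pi f_\pi$, according to the finitely many automorphic representations that it involves. Each $f_\pi$ has property (1) of that proposition. Let $\rho_\pi$ be the associated semisimple $\ell$-adic representation, with $\tr\rho_\pi(\sigma_v)$ equal to the eigenvalue of $T_v$.

Let $\Sigma_0\not\ni\eta$ be a finite set of primes containing those of $S$, those above $\ell$, the prime $\eta'$, and the support of $s$. We also require that $F/\Q$ and $f$ are unramified outside $\Sigma_0\cup\{\eta\}$. Let $K_1/F$ be a finite Galois extension, unramified outside $\bar\Sigma_0\cup\{\eta\}$, that contains $\mu_\ell$ and the class field of $G'$, and over which all $\rho_\pi$ have pro-$\ell$ image. For $\Sigma\supset\Sigma_0$, let $\Pi_\Sigma$ be the Galois group over $F$ of the maximal pro-$\ell$ extension of $K_1$ unramified outside $\bar\Sigma\cup\{\eta\}$.

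The group $\Pi_{\Sigma_0}$ has open Frattini subgroup. By Chebotarev's theorem we can choose $\Sigma$ and decomposition groups $\cG_v$ ($v\in\Sigma$) that generate it. They then generate $\Pi=\Pi_\Sigma$. Indeed, the kernel of $\Pi\to\Pi_{\Sigma_0}$ is normally generated by inertia groups at $\Sigma$, so the claim follows from Burnside's basis theorem over $K_1$. Let $\mathcal F$ be the free profinite product of the $\cG_v$ for $v\in\Sigma$. It surjects onto $\Pi$, and $I(\mathcal F)=\bigoplus_v\Z_\ell[[\mathcal F]]I(\cG_v)$.

Let $M$ be a large integer. Let $K$ be the abelian extension generated by $\mu_{\ell^M}$, the class field of $G'$, and the finite order characters attached to the Eisenstein $\pi$. It is tame at $\eta$, and $\Sigma$ is large for $(K,\{\eta\})$. Put
\[
\mathsf R=\Z_\ell[\Gal(K/F)]/(1+c_v:v\in S_\infty).
\]
For real $v$, let $\mathsf a_v:\mathsf R\otimes M_v\to\mathsf R$ be the isomorphism with $dc_v\mapsto-1$. Thus $\iota_v=(1-c_v)\mathsf a_v$. By \eqref{presentation}, these forms give a surjection $\mathsf R\otimes P\to\mathsf R^n$. Its kernel is free of rank $d=\#\Sigma-1$.

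Number $\Sigma$ as $0,\dots,d$, with $\fr$ as $0$. We can choose $p_1,\dots,p_d$ in that kernel such that
\begin{equation}\label{contract}
\det(d'_u(p_j))_{1\le j,u\le d}=\Det_\fr(d'_u,\mathsf a_v)(\lambda z)
\end{equation}
for all linear maps $d'_u$ from $M_u$ to an $\mathsf R$-algebra.

Each $p_j$ maps into the kernel of $\mathsf R\otimes M(\mathcal F)\to\mathsf R\otimes M(\Pi)$. This kernel consists of the elements $dr$ with $r\in\ker(\mathcal F\to\Pi)$. Choose such an $r_j$ for $p_j$, and write
\[
r_j-1=\sum_ur_{ju},\qquad r_{ju}\in\Z_\ell[[\mathcal F]]I(\cG_u).
\]

\begin{defn}
Let $\cA$ be a finite $\cO$-algebra or a finite-dimensional $\overline\Q_\ell$-algebra. A \emph{system} over $\cA$ is a pair of continuous homomorphisms $\rho:\Pi\to GL_2(\cA)$ and $\xi:\mathcal F\to\cA^\times$ with the following property. For each $v\in\Sigma$, the columns of all the matrices $\rho(g)-\xi(g)$ with $g\in\cG_v$ are proportional.
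\end{defn}

Given a system, put $\varrho=\xi\cdot{}^t\rho^{-1}$, $B_{ju}=\varrho(r_{ju})$ and $\gamma_j=1-\xi(r_j)$. Let $\mathcal R_u$ be spanned by the rows of the $\varrho(g)-1$ with $g\in\cG_u$. The hypotheses of Lemma \ref{trace} hold, and we obtain an element of $\cA$. Carry out this construction with $[t]^{-1}\lambda z$ in place of $\lambda z$, and sum over $t\in\F_p^\times$ with weights $\psi(t)$. We call the result $\Delta(\rho,\xi)$.

Simultaneously for any finite collection of systems, $\Delta$ is a limit of $\cO$-linear combinations of monomials
\begin{equation}\label{monomial}
\xi(t)\prod_i\tr\rho(g_i)\qquad\Big(t\in F_\Sigma^\times=\prod_{v\in\Sigma}F_v^\times,\ g_i\in\Pi\Big).
\end{equation}

\subsection{The value of $\Delta$ on $f$}

Put $\varpi=\prod_{v\in\Sigma}\varpi_v$. For $t\in F_\Sigma^\times$ consider the $\ell$-adic limit
\[
a^\infty_\pi(t)=\lim_{j\to\infty}a(t\varpi^{j!};f_\pi).
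\]
We recall the relevant facts about Kirillov models and local-global compatibility.

For small $y_v$, the function $y_v\mapsto a(y;f_\pi)$ is a combination of at most two characters, called the exponents. If the two coincide, one of them is multiplied by ${\rm ord}_v$. For $v\nmid\ell$, the results of \cite{Ca,Ta} give the following.
\begin{itemize}
\item A principal series has as exponents the two constituents of $\rho_\pi|_{\cG_v}$, and there is no monodromy.
\item A special representation has one exponent, which is a quotient of $\rho_\pi|_{\cG_v}$.
\item A supercuspidal representation has no exponent.
\end{itemize}
For $v\mid\ell$ the exponents are integral at $\varpi_v$, and at most one is a unit. If there is a unit exponent at every $v\mid\ell$, then each of them is a quotient of $\rho_\pi|_{\cG_v}$. This is \cite[Theorem 2]{Wi}, applied to a twist of $\pi$ by a character of finite order.

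So the limit exists and retains exactly the unit exponents. Let $\cA_\pi$ be the algebra generated by the translations $\xi_\pi(t)$, $t\in F_\Sigma^\times$, acting on the span of the translates of $a_\pi^\infty$. Then $(\rho_\pi,\xi_\pi)$ is a system over $\cA_\pi$. The only case needing comment is that of equal exponents. There all the $\rho_\pi(g)-\xi_\pi(g)$ are multiples of one matrix $\mathsf N-\varepsilon$, with $\mathsf N$ a nilpotent matrix over $\overline\Q_\ell$ and $\varepsilon^2=0$. This matrix has determinant zero.

Put $\ev_\pi(X)=(Xa_\pi^\infty)(1)$ for $X\in\cA_\pi$.

\begin{lem}\label{classical}
As $M\to\infty$, the value $\ev_\pi\Delta(\rho_\pi,\xi_\pi)$ tends to $p\,a_0(1;\mathbf wf_\pi)$.
\end{lem}

\begin{proof}
If $\pi$ is cuspidal, then $\rho_\pi$ is irreducible. The groups $\cG_v$ generate $\Pi$, so the modules $\mathcal R_u$ cannot all lie on one line modulo a maximal ideal of $\cA_\pi$. Lemma \ref{trace}(1) gives $\Delta=0$, as required.

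Let $\pi$ be Eisenstein. Then $\rho_\pi=\alpha\chi_{\rm cyc}^{k-1}\oplus\beta$, with $\alpha$ and $\beta$ of finite order and tame at $\eta$. The character $\theta=\alpha\beta^{-1}\chi_{\rm cyc}^{k-1}$ is totally odd. We use the classical Fourier expansion. The holomorphic Eisenstein series in $\pi$ are attached to test functions $\Phi'$ on $\A_f^2$, and have
\begin{align*}
a(y)&=\int\Phi'(t,y/t)\,\alpha(t)|t|^{1-k}\beta(y/t)\,d^\times t,\\
a_0(1)&=2^{-n}\int\Phi'(t,0)\,\alpha\beta^{-1}(t)|t|^{1-k}\,d^\times t.
\end{align*}
The second integral is defined by analytic continuation, and each $O_v^\times$ has volume one. The group $SL_2(\F_p)$ acts through its action on $\Phi'_\eta$.

By Proposition \ref{form}(1) and the injectivity of the Kirillov model, we may take $\Phi'_\eta=\Phi_\eta$. By linearity we may assume that $\Phi'$ is a product, with component $\one_{O_v^2}$ outside $\Sigma\cup\{\eta\}$. Let $\zeta_v$ be the local factor at $v$ of the second integral. For $\mathbf w\Phi_\eta$, direct summation gives the local factor
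\[
\frac{\theta^{-1}(\fg)}{p(p-1)}\cdot\frac{1-p\theta(\eta)}{1-\theta(\eta)},
\]
where $\theta(\eta)=0$ in the ramified case. Hence
\begin{equation}\label{constant}
p\,a_0(1;\mathbf wf_\pi)=2^{-n}\theta^{-1}(\fg)\,L_{\bar\Sigma,\eta}(\alpha\beta^{-1},1-k)\cdot\frac1{p-1}\prod_{v\in\Sigma}\zeta_v.
\end{equation}

Since $k\ge3$, the exponents are distinct and $\cA_\pi$ is a product of fields. On each factor, $\xi_\pi|_{\cG_v}$ is one of the two constituents of $\rho_\pi$, and it is $\beta$ for $v\mid\ell$. If the constituents at $\fr$ and at some $u$ differ, then column $u$ of the determinant in Lemma \ref{trace}(2) is zero. So $\Delta$ is supported on the factor where $\xi_\pi=\beta$ at all places.

For small $y$ we have
\begin{equation}\label{small}
\Phi'_v(t,y/t)=\Phi'_v(t,0)+\Phi'_v(0,y/t)-\Phi'_v(0,0).
\end{equation}
Therefore the component of $a^\infty_\pi(1)$ on this factor is $(p-1)^{-1}\prod_{v\in\Sigma}\zeta_v$. On the same factor $B'_{ju}=\theta^{-1}(r_{ju})$. Modulo $\ell^M$ the character $\theta$ factors through $\mathsf R$, and $\iota_v=2\mathsf a_v$ over $\mathsf R$ for real $v$. So \eqref{contract} and \eqref{stick} give
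\[
2^n\Delta\equiv\theta^{-1}(\fg\,\Theta_{K,\bar\Sigma,\eta})\pmod{\ell^M}.
\]

By the interpolation theorem of Deligne and Ribet \cite{DR}, the right side tends to $\theta^{-1}(\fg)L_{\bar\Sigma,\eta}(\alpha\beta^{-1},1-k)$. To reduce to their setting, introduce an auxiliary unramified smoothing prime and use
\[
\Theta_{K,\bar\Sigma,\eta}=\Theta_{K,\bar\Sigma\cup\eta}-\sigma_\eta^{-1}\sum_{t\in\F_p^\times}[t]\cdot\Theta_{K^{\rm ur},\bar\Sigma},
\]
where $K^{\rm ur}$ is the inertia field at $\eta$. Comparing with \eqref{constant} proves the lemma.
\end{proof}

\subsection{The value of $\Delta$ on $\ba$}

Let $\bar{\mathsf R}=\Bbbk[G']/(1+c_v:v\in S_\infty)$. The map $\pr$ factors through $\bar{\mathsf R}$, and we regard $\ba$ as $\bar{\mathsf R}$-valued. By \eqref{small}, for $g\in F_v^\times$ and small $y$ we have
\begin{equation}\label{difference}
[g]^{-1}\ba_v(gy)-\ba_v(y)=
\begin{cases}\phi_v(g)&v\in V_f,\\
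\sum_t\big(\Phi_v(gt,0)-\Phi_v(t,0)\big)[t]&v\notin V.\end{cases}
\end{equation}
This is independent of $y$. Since $\bar{\mathsf R}$ is finite, $\ba(t\varpi^j)$ is eventually periodic in $j$. So $\ba^\infty(t)=\lim_j\ba(t\varpi^{j!})$ exists.

Let $\cA_0$ be the $\bar{\mathsf R}$-algebra generated by the translations $\xi_0(t)$, acting on the span of the translates of $\ba^\infty$. Let $\theta_0:\Pi\to G'\to\bar{\mathsf R}^\times$ be the tautological character. By \eqref{difference},
\begin{equation}\label{quadratic}
(\xi_0(g')-1)(\xi_0(g)-\theta_0(g))=0\qquad(g,g'\in\cG_v).
\end{equation}
So $\rho_0={\rm diag}(\theta_0,1)$ and $\xi_0$ form a system. Put $\ev_0(X)=\pr((X\ba^\infty)(1))$.

\begin{lem}\label{arith}
The value $\ev_0\Delta(\rho_0,\xi_0)$ is the coefficient of $s$ in $\fg\,\phi(\lambda\epsilon_{H_J,S,\eta})$.
\end{lem}

\begin{proof}
We have $\ba_\fr=\one_{O_\fr}$, so $\xi_0=1$ on $\cG_\fr$. Lemma \ref{trace}(2) therefore applies, with $B'_{ju}=(\xi_0\theta_0^{-1})(r_{ju})$. Each term of this determinant has, for every $u\neq0$, a factor $\xi_0\theta_0^{-1}(g)-1$ with $g\in\cG_u$. By \eqref{quadratic}, we may replace $\xi_0$ by $1$ everywhere else in that term. When we apply the determinant to $\ba^\infty$, its entries thus become the values on the $p_j$ of the cocycles \eqref{difference}.

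These cocycles are the $d_v^\#$, with $d_v$ as in \eqref{columns}, up to two kinds of extra factors. There is a factor $[s_v]$ at each place in the support of $s$. At $\eta'$ there is the sum of the elements of $\ker(G'\to G)$, which turns the coefficient of $1$ in $G'$ into the coefficient of $1$ in $G$. By \eqref{contract}, $\ev_0\Delta$ is therefore the coefficient of $s$ in
\[
\fg\prod_{v\in S_\infty\setminus V}(1-c_v)\cdot\Det_\fr(d_u,\mathsf a_v)(\lambda z).
\]
For real $v\notin V$ we have $(1-c_v)\mathsf a_v=\iota_v$. For real $v\in V$ we have $\mathsf a_v=\phi_v$ modulo $2$. Lemma \ref{RS} completes the proof.
\end{proof}

\begin{prop}\label{depleted}
Under (C2), we have $Z_{S,\eta}=\phi(\lambda\epsilon_{H_J,S,\eta})$.
\end{prop}

\begin{proof}
Consider a monomial \eqref{monomial}. Choose distinct primes $\fq_i\notin\Sigma\cup\{\eta\}$ whose Frobenius classes approximate the classes of the $g_i$. Apply Proposition \ref{form}(2) to $y=t\varpi^{j!}\prod_i\varpi_{\fq_i}$ and pass to the limit. It follows that $\sum_\pi\ev_\pi$ of the monomial lies in $\cO$ and reduces to $\ev_0$ of the monomial. By continuity the same holds for $\Delta$.

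Now let $M\to\infty$. By Lemmas \ref{classical} and \ref{arith} and Proposition \ref{form}(3), the elements $\fg Z_{S,\eta}$ and $\fg\,\phi(\lambda\epsilon_{H_J,S,\eta})$ have the same coefficient at $s$. The element $s$ was arbitrary and $\fg$ is a unit.
\end{proof}

\section{Proof of the main theorem}

\subsection{Removal of the place $\fr$}

For $T$ consisting of primes of degree one not dividing $\ell$, put
\[
x_{S,T}=Z_{S,T}-\phi(\lambda\epsilon_{H_J,S,T})\in\Bbbk[G].
\]
This is compatible with change of level. Let $\fq$ be a prime of degree one with a new residue characteristic. If $J_\fq=O_\fq^\times$, then
\begin{equation}\label{euler}
x_{S\cup\fq,T}=(1-\sigma_\fq^{-1})x_{S,T},\qquad x_{S,T\cup\fq}=(1-N\fq\,\sigma_\fq^{-1})x_{S,T}.
\end{equation}
With $J_\fq=1+\fq$ in the first two terms and $J_\fq=O_\fq^\times$ in the last, we have
\begin{equation}\label{ramified}
x_{S,T\cup\fq}=x_{S\cup\fq,T}-\sigma_\fq^{-1}\mathsf N_\fq\,x_{S,T},\qquad\mathsf N_\fq=\sum_{t\in(O/\fq)^\times}[t].
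\end{equation}
Each relation holds separately for the two terms of $x$. For $Z$ it follows from the definition of $\Phi_{S,T}$ and transfer. For $\epsilon$ it follows by comparing Euler factors at each character.

\begin{prop}\label{all}
Let $\eta\nmid\ell$ have degree one, and let $J_\eta=O_\eta^\times$. Then $x_{S,\eta}=0$.
\end{prop}

\begin{proof}
Choose $\fq$ as in Lemma \ref{primes}, with a new residue characteristic, and take $J_\fq=1+\fq$. Then $\mathsf N_\fq$ is an $\ell$-adic unit times the sum of the elements of the inertia group at $\fq$. So multiplication by $\mathsf N_\fq$ in \eqref{ramified} is injective. Proposition \ref{depleted} and change of level give $x_{S\cup\fq,\eta}=0$. By \eqref{euler} and \eqref{ramified}, it suffices to prove
\begin{equation}\label{goal}
(1-N\eta\,\sigma_\eta^{-1})x_{S,\fq}=0.
\end{equation}

Proposition \ref{depleted} also gives $(1-\sigma_\fr^{-1})x_{S,\fq}=x_{S\cup\fr,\fq}=0$ for almost all primes $\fr$ of degree one. So $x_{S,\fq}$ is invariant under the Galois group. We claim that $(1+c_v)x_{S,\fq}=0$ for some real $v$.

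If $V$ contains a real place, the claim is trivial, since then $2=0$. Suppose that $V$ is finite and $n\geq2$. Then $\epsilon$ is supported on totally odd characters, and the claim follows from \eqref{odd}.

Suppose that $F=\Q$. By Proposition \ref{depleted} we may assume $S=V\cup\{\infty\}$. Let $\gamma_1,\dots,\gamma_r$ be a basis of the group $\Gamma$ at level $1+\fq$, with $\det({\rm ord}_{v_i}\gamma_j)>0$. The class $\kappa$ is represented by a test function with value $\det(\phi_{v_i}(\gamma_j))$ at $0$, and $\Phi_{S,\fq}(0)=-1$. The Abel sum over the whole line vanishes. Hence
\[
(1+c_\infty)Z_{S,\fq}=\det(\phi_{v_i}(\gamma_j))\sum_g[g].
\]
The element $(1+c_\infty)\epsilon_{H_J,S,\fq}$ is supported on the trivial character, where its regulator is $(N\fq-1)\prod_i\log Nv_i$. So it equals
\[
\sum_{\pi\in\mathfrak S_r}\sgn(\pi)\,\gamma_{\pi(1)}\otimes\dots\otimes\gamma_{\pi(r)}\otimes\sum_g[g].
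\]
Since $\lambda=1$, the claim follows.

Thus $x_{S,\fq}$ is invariant and killed by $2$. If $\ell$ is odd, it is zero. If $\ell=2$, then $N\eta$ is odd and the left side of \eqref{goal} is $(1-N\eta)x_{S,\fq}=0$.
\end{proof}

\subsection{The general identity}

\begin{thm}\label{general}
Assume (C1). Let $\ell$ be a prime, with $\ell=2$ if $V$ contains a real place. Let $\lambda$ be an admissible multiplier. Then $\lambda\epsilon_{H,S,T}\in\Z_\ell\otimes\Lambda_{H,S,T}$, and for all $J$,
\[
\loc_J(\lambda\epsilon_{H,S,T})=\epsilon_J^{\rm an}\quad\text{in }\ \Z_\ell\otimes\bigotimes_{v\in V}N_v\otimes\Z[\Gal(H/F)].
\]
\end{thm}

\begin{proof}
Both sides are compatible with shrinking $J$ and with norms. So we may assume that $J$ is a level outside $V$ and that $H=H_J$. It suffices to compare the images under each $\phi$.

Suppose first that $T$ contains a prime $\eta\nmid\ell$ of degree one. Removing a prime above $\ell$ from $T$ does not change $\Z_\ell\otimes\Lambda_{H,S,T}$, and it changes $\epsilon_{H,S,T}$ by a unit. So the integrality follows from Lemma \ref{RS}. By Proposition \ref{hirose}, the difference of the images under $\phi$ is
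\[
x_{S,\eta}\prod_{\fq\in T\setminus\{\eta\}}(1-N\fq\,\sigma_\fq^{-1}),
\]
which is zero by Proposition \ref{all}.

Otherwise $T$ contains a prime $\eta$ with $N\eta=\ell\ge n+2$. The ramification index of $H/\Q$ above $\eta$ is at most $n<\ell-1$, so $\mu_\ell\not\subset H$. Choose a prime $\fq$ of degree one, with a new residue characteristic, that splits in $H$ and has $N\fq\not\equiv1\pmod\ell$. Adding $\fq$ to $T$ does not change $\Z_\ell\otimes\Lambda_{H,S,T}$. By Proposition \ref{hirose} and the Euler factor relation for $\epsilon$, it multiplies both sides by the unit $1-N\fq$. This reduces us to the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $V$ contains no real place. If $n\geq2$, then $\epsilon_{H,S,T}$ is supported on totally odd characters. If $n=1$, then $\lambda=1$. So $\lambda\epsilon_{H,S,T}=\epsilon_{H,S,T}$ for every $\ell$, and Theorem \ref{general} gives (1).

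Suppose that $V$ contains a real place, and take $\ell=2$. Any $\epsilon'\in\Lambda_{H,S,T}$ congruent to $\lambda\epsilon_{H,S,T}$ modulo $2$ satisfies (2). Under the hypothesis of (3), the multiplier $\lambda=1$ is admissible, which gives (3).

Finally, the left side of the identity in Theorem \ref{general} does not involve $(v_0,e)$.
\end{proof}

\end{document}
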